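# REGULATORS OF FAMILIES OF FLAT BUNDLES ARE GENERICALLY TORSION

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Reznikov [25] proved that the Chern classes $c_i$, $i\ge 2$, of a flat bundle on a smooth complex projective variety are torsion in Deligne cohomology. He did so by showing that the secondary classes which lift them are torsion. Here we let both the variety and the bundle move.

Let $f:X\to S$ be a smooth projective morphism with connected fibres, over a smooth connected quasi-projective complex variety. A *relative flat bundle* is an algebraic vector bundle $E$ on $X$ with an integrable connection $E\to E\otimes\Omega^1_{X/S}$. Lift the connection to a $C^\infty$ connection of type $(1,0)$. The curvature lies in the ideal generated by $f^*\Omega^1_S$. For $i>\dim S$ the Cheeger–Simons character [10] is therefore a class
$$\hat c_i(E)\in H^{2i-1}(X,\mathbb C/\mathbb Z),$$
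independent of the lift.

**1.1 Theorem.** *There is a dense Zariski open set $U\subset S$ such that $\hat c_i(E)$ is torsion on $f^{-1}(U)$ for every $i\ge\dim S+2$. Hence $c_i(E)$ is torsion in the Deligne cohomology of the complex manifold $f^{-1}(U)$. If $S$ is projective, or more generally if the connection is logarithmic at infinity, then $c_i(E)$ is also torsion in the Deligne–Beilinson cohomology of $f^{-1}(U)$.*

When $S$ is a point this is Reznikov's theorem. The bound on $i$ is sharp (5.1).

**1.2** Reznikov's theorem was extended by Iyer and Simpson [18] to canonical extensions across a normal crossings divisor. There the connection is flat in all directions. In 1.1 it is flat only along the fibres. The monodromy representation varies with the fibre, and $\pi_1(S)$ may have no finite orbit on the character variety, so there is no representation of $\pi_1(X)$ to which Borel's theorem could be applied.

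The motivation is Bloch's stronger conjecture [6], that $c_i$ of a flat bundle lies in the step $F^iCH^i_{\mathbb Q}$ of the Bloch–Beilinson filtration. Reznikov's theorem is the case $i=2$; see [22, §1.1]. For the filtration defined by spreading out [24], the conjecture predicts that $c_i(E)$ vanishes rationally over the generic point of $S$ when $\dim S\le i-2$. Theorem 1.1 proves this for the secondary classes of all families. It does not settle the conjecture itself; the missing comparison is described in 5.2.

**1.3** The restriction on $\dim S$ can be traded for a restriction on the Leray degree. Put $R^b=R^bf_*\mathbb Q$. For any $S$ and any $a\le i-2$, the secondary Chern character has a well-defined component
$$\kappa_i^a(E)\in H^a(S,R^{2i-1-a}\otimes\mathbb C/\mathbb Q).$$

**Main Theorem.** *For every relative flat bundle, all the classes $\kappa^a_i(E)$ with $a\le i-2$ vanish on a dense Zariski open subset of $S$.*

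**1.4** The Main Theorem will be deduced from a statement about Higgs bundles. Let $N_{Dol}\to S$ be a component of the relative moduli space, generically stable. Let $A\subset N_{Dol}$ be the union of the regular fibres of the Hitchin map (see 2.3). Harmonic metrics turn $A$ into a smooth family of flat bundles.

**Theorem.** *The set $A$ is Zariski open and dense in $N_{Dol}$, and the classes $\kappa_i^a$, $a\le i-2$, vanish on it.*

We keep Reznikov's two inputs: harmonic metrics kill the volume regulators, and Borel's theorem then kills the class. The new point is to make Borel's theorem applicable. We push the Hitchin fibres to infinity in the character variety. We show that the neighbourhoods in which they end up are defined over $\overline{\mathbb Q}$, and that their cohomology is carried by Tate motives, coherently over $S$.

This picture at infinity is suggested by the geometric $P=W$ conjecture of Katzarkov, Noll, Pandit and Simpson [19]; see [15] for its link with weights and [17] for recent progress on curves. No case of that conjecture is assumed.

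## 2. Proof of the Main Theorem

In this section we assume Theorem 1.4.

**2.1** Fix an isomorphism $Rf_*\mathbb Q\simeq\bigoplus R^b[-b]$, which exists by Deligne's theorem, and use it after every base change. Let $T\to S$ be a smooth map from a manifold. Let $V$ be a $C^\infty$ bundle on $X_T$ with a flat connection along the fibres, and extend this to a connection $D$. Let $\widehat{ch}_i(D)$ be its differential character with values in $\mathbb C/\mathbb Q$, normalized to be real when $D$ is unitary.

Let $I$ be the ideal generated by the 1-forms on $T$. The curvature of $D$ lies in $I$. So the curvature of $\widehat{ch}_i(D)$, and the transgression form between two extensions, lie in $I^i$. Over any polyhedron of dimension $\le i-1$ mapping to $T$, the character is thus a cohomology class independent of $D$.

Apply this to the $(i-1)$-skeleton of $T$, which has the same cohomology as $T$ in degrees $\le i-2$. We get classes
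$$\kappa_i^a(V)\in H^a(T,R^b\otimes\mathbb C/\mathbb Q),\qquad a\le i-2,\quad b=2i-1-a .$$
They are additive in exact sequences and natural in $T$, hence invariant under homotopies of the family. From now on $i,a,b$ are fixed and we write $\kappa$. Since $b\ge3$, we may assume that the fibres of $f$ have dimension at least two.

**2.2 Lemma.** *If $V$ has a smooth metric which is harmonic on every fibre, then $\kappa(V)$ has coefficients in $R^b\otimes\mathbb R/\mathbb Q$.*

*Proof* (cf. [21], [25]). Along the fibres write $D=\nabla+\theta+\theta^*$, with $\nabla$ unitary and $\theta$ the Higgs field. By [26] all the connections
$$D_\lambda=\nabla+\lambda^{-1}\theta+\lambda\theta^*,\qquad\lambda\in\mathbb C^*,$$
are flat along the fibres. The families $D_1$ and $D_{-1}$ are homotopic. They are also adjoint, so their classes are complex conjugate. ∎

**2.3** By the trace map, generic vanishing can be tested after a dominant étale base change. We make such changes freely. Thus we may assume that $f$ has a section $x$. We may also assume that $X$ contains a smooth family $C\to S$ of curves of genus $\ge2$, with $\pi_1(C_y)\to\pi_1(X_y)$ onto for all $y\in S$.

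Fix a rank $n$. The character varieties $M_y$ of the fibres are affine, are defined over $\mathbb Q$, and form a local system of varieties on $S$. Let $M_y^\circ$ be the set of irreducible representations which are smooth points of the reduced variety. Let $M_{Hod}\to S\times\mathbb A^1$ be the moduli space of semistable $\lambda$-connections with vanishing Chern classes. Its fibres at $\lambda=1$ and $\lambda=0$ are $M_{dR}$ and $M_{Dol}$. We use the following results of Simpson ([27]; [28, §§4, 9, 10]).

(a) Sending a harmonic bundle and a number $\lambda$ to $(\bar\partial+\lambda\theta^*,\ \lambda\partial+\theta)$ gives a homeomorphism $M_y\times\mathbb C\to M_{Hod,y}$. It preserves irreducibility and the formal type of singularities.

(b) The morphism $M_{Hod,y}\to\mathbb A^1$ is étale locally a product.

(c) Every $\mathbb G_m$-orbit in $M_{Hod,y}$ has a limit as $t\to0$.

The harmonic metric of an irreducible flat bundle is unique up to a scalar [13]. By the implicit function theorem it can be chosen to depend smoothly on the bundle and on $y$.

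Let $N_y$ be an irreducible component of $M_y$ containing irreducible representations, and put $N_y^\circ=N_y\cap M_y^\circ$. After a base change $N_y$ is invariant under monodromy. It then defines flat bundles $N^\circ\subset N$ of varieties over $\overline{\mathbb Q}$. It also defines irreducible varieties $N_{Hod}$, $N_{dR}$, $N_{Dol}$ over $S$, whose fibres correspond to $N_y$ under (a).

Over the irreducible locus a universal bundle $\mathcal E$ exists only locally, but
$$\mathcal U=\operatorname{Hom}(\mathcal E_x,\mathcal E)$$
is globally defined. Its members are the bundles $E^{\oplus n}$, and it has a canonical harmonic metric. Write $\kappa$ for $\kappa(\mathcal U)$. By 2.2 it is real on $N^\circ$, for every choice of the component.

Let $\mathbb A_y=\bigoplus_{j=1}^nH^0(C_y,K^j)$, with $t\in\mathbb C^*$ acting by $t^j$ on the $j$-th summand. Restriction to $C$ embeds $N_y$ as a closed subset of the character variety of $C_y$, and gives a proper equivariant Hitchin map $h:N_{Dol}\to\mathbb A$.

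Let $B\subset h(N_{Dol})$ consist of the nonzero points at which $h(N_{Dol})$ is smooth over $S$, and over which $h$ is smooth with fibre contained in $N^\circ$. Put $A=h^{-1}(B)$. If $N_y$ is a point, put $A=N_{Dol}$. This is the set in Theorem 1.4. It is stable under $\mathbb C^*$.

**2.4** Let $K=\mathbb C(S)$. For a smooth $K$-variety $Y$, spread $Y$ out over open sets of $S$ and take the direct limit of the cohomology with coefficients in $R^b\otimes\mathbb C/\mathbb Q$. This theory has étale excision, homotopy invariance and purity. Let $\mathcal H^a$ be the associated Zariski sheaf.

For connected $Y$, the Bloch–Ogus theorem ([7], [12]) identifies $H^0(Y,\mathcal H^a)$ with the group of classes at the generic point having zero residue along every divisor. This group is unchanged on passing to an affine space bundle over $Y$.

Let $\tilde N$ be the functorial resolution of $N_{Hod}$ over $K$. It is $\mathbb G_m$-equivariant. By (b) it is smooth over $\mathbb A^1$, and its fibre $\tilde N_0$ at $\lambda=0$ is a resolution of $N_{Dol}$. Over $\lambda\neq0$ it equals $\tilde N_{dR}\times\mathbb G_m$. Let $\kappa'$ be the pull-back of $\kappa$ to $N^\circ_{dR}\times\mathbb G_m$.

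*The class $\kappa'$ extends to a section of $\mathcal H^a$ on $\tilde N$ which vanishes on $\tilde N_0$.*

First take a divisor of $\tilde N_{dR}$. The space $M_{dR}$ is a good quotient of the space of framed flat bundles. So after a finite extension of the valuation ring of the divisor, the generic flat bundle extends to a relative flat bundle over that ring. Then $\kappa$ extends. Since the coefficients are $\mathbb Q$-vector spaces, its residue was already zero.

The only other divisor is $\tilde N_0$. In the coordinates (a), the class $\kappa'$ lives on $N^\circ\times\mathbb C^*$ and is the class of the family $D_\lambda$. For $|\lambda|=1$, the connection $D_\lambda$ belongs to the harmonic bundle with Higgs field $\lambda^{-1}\theta$. As $A$ is stable under $\mathbb C^*$, Theorem 1.4 shows that $\kappa'$ vanishes on $A\times S^1$, and so on $A\times\mathbb C^*$. By Mayer–Vietoris it extends to the Zariski open set
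$$(N^\circ\times\mathbb C^*)\cup(A\times\mathbb C)$$
by a class vanishing on $A\times\{0\}$. Since $A$ is dense in $\tilde N_0$, the claim follows.

**2.5** By (c), all $\mathbb G_m$-orbits in $\tilde N$ have limits. The Białynicki-Birula decomposition gives a dense invariant open set $W\subset\tilde N$ which is an affine space bundle over a component $P$ of the fixed locus. We have $P\subset\tilde N_0$. So our section vanishes on $P$, hence on $W$, hence on $\tilde N$. In particular $\kappa$ is Zariski locally zero on the part of $\tilde N_{dR}$ lying over irreducible bundles.

Now let $E$ be any relative flat bundle. After a base change it has a filtration whose quotients are irreducible on all fibres. By additivity we may assume that $E$ itself is irreducible. It defines a $K$-point of some $N_{dR}$, which lifts to $\tilde N_{dR}$ after a finite extension. Shrink $S$ so that $x^*E$ is trivial. Then $\mathcal U$ pulls back to $E^{\oplus n}$, and $n\kappa(E)$ vanishes generically. This proves the Main Theorem.

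**2.6** *Proof of Theorem 1.1.* Take $U$ affine. It has the homotopy type of a complex of dimension $\le\dim S\le i-2$. So over $U$ the class $\widehat{ch}_i$ is the sum of the $\kappa_i^a$.

Rationally, $c_i(E)$ is a multiple of $ch_i(\gamma^i(E-n))$. The virtual bundle $\gamma^i(E-n)$ is a combination of exterior powers of $E$. Applying the Main Theorem to these, we see that $\hat c_i(E)$ is torsion over a suitable $U$.

The differential character of a $(1,0)$-connection lifts the Chern class in Deligne cohomology. *Logarithmic at infinity* means that $E$ extends to a normal crossings compactification of $X$ on which the relative connection is locally induced by a logarithmic connection. In that case a partition of unity gives a lift with logarithmic poles, and the character of such a lift maps to the Deligne–Beilinson class [14]. ∎

## 3. The Hitchin Map at Infinity

We show that the direction in which a point goes to infinity in the Hitchin base can be read off from the growth of regular functions on the character variety.

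**3.1** Let $\mathcal P$ be the symmetric space of positive Hermitian $n\times n$ matrices, and $\mathfrak a_+\subset\mathbb R^n$ the cone of decreasing sequences. Let $\mathbf d(P,Q)\in\mathfrak a_+$ be the list of logarithms of the eigenvalues of $P^{-1}Q$, so that $\operatorname{dist}=|\mathbf d|$. For a tangent vector $\xi$ at $P$, let $\mathbf d(\xi)$ be the list of eigenvalues of $P^{-1}\xi$. For $\mu\in\mathfrak a_+$ the function $\langle\mu,\mathbf d\rangle$ satisfies the triangle inequality, by the Gelfand–Naimark inequalities.

**Lemma.** *For any four points of $\mathcal P$,*
$$\operatorname{dist}^2(P,Q')+\operatorname{dist}^2(P',Q)-\operatorname{dist}^2(P,Q)-\operatorname{dist}^2(P',Q')\le2\langle\mathbf d(P,P'),\mathbf d(Q,Q')\rangle .$$

*Proof.* Join $P$ to $P'$ and $Q$ to $Q'$ by geodesics $P_s,Q_t$. The left side is $-\iint\partial_s\partial_t\operatorname{dist}^2(P_s,Q_t)$.

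At a given $(s,t)$, normalize so that $P_s=1$ and $Q_t=e^Z$ with $Z=\operatorname{diag}(z_j)$. Write $\dot P=\xi$ and $\dot Q=e^{Z/2}\eta e^{Z/2}$. Differentiating the matrix logarithm gives
$$-\tfrac12\partial_s\partial_t\operatorname{dist}^2=\operatorname{tr}(\xi\tilde\eta),\qquad\tilde\eta_{jk}=\frac{(z_j-z_k)/2}{\sinh((z_j-z_k)/2)}\,\eta_{jk}.$$
The function $z/\sinh z$ is the Fourier transform of a probability measure [4]. So $\tilde\eta$ is an average of unitary conjugates of $\eta$. By von Neumann's trace inequality, $\operatorname{tr}(\xi\tilde\eta)\le\langle\mathbf d(\xi),\mathbf d(\eta)\rangle$. ∎

**3.2** Trivialize $C\to S$ locally as a family of smooth surfaces, and give each $C_y$ its hyperbolic metric. All constants below are locally uniform in $y$. Let $UC$ be the unit tangent bundle, with its invariant probability measure and geodesic flow $\phi_r$. Norms and products of functions on $UC$ are those of $L^2$.

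For a point $z$ of the character variety of $C$, let $u:\tilde C\to\mathcal P$ be an equivariant harmonic map for its semisimple representative. Put
$$k_z(v)=\mathbf d(du(v)),\qquad v\in UC.$$
Up to a universal factor, this lists the eigenvalues of $\theta(v)+\theta(v)^*$.

For $s\in\mathbb A_y$ with roots $\lambda_j$, define $k_s$ in the same way from the numbers $2\operatorname{Re}\lambda_j(v)$. The function $k_s$ is continuous and depends continuously on $(y,s)$. It determines $s$, and $k_{t\cdot s}=tk_s$ for $t>0$. We have
$$\sup|du|\le c\,\|k_z\|,\qquad\|k_z-k_{h(z)}\|^2\le c\,\|k_z\|.\tag{1}$$

Indeed, Hitchin's equations give $\Delta|\theta|^2\ge c^{-1}|[\theta,\theta^*]|^2-c|\theta|^2$. The first estimate is the usual bound for subsolutions. Integrating gives $\|[\theta,\theta^*]\|\le c\|\theta\|$. The off-diagonal part $\nu$ of a unitary triangular form of $\theta$ satisfies Henrici's inequality $|\nu|^2\le c|[\theta,\theta^*]|$. This gives the second estimate.

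Fix a small $r>0$. For $v\in U\tilde C$ let $p,p'$ be the base points of $v$ and $\phi_rv$. Put $\bar k=r^{-1}\int_0^rk\circ\phi_t\,dt$. For $\mu:UC\to\mathfrak a_+$ and a locally bounded measurable equivariant map $w:\tilde C\to\mathcal P$, set
$$L_\mu(w)=\frac1r\int_{UC}\big\langle\mu(v),\mathbf d(w(p),w(p'))\big\rangle .$$

**Lemma.** *For all $\mu$ and $w$,*
$$L_\mu(u)\le\langle\mu,\bar k_z\rangle,\qquad L_{\bar k_z}(w)\ge(1-cr^2)\|k_z\|^2 .$$

*Proof.* The first inequality is the triangle inequality along the geodesic from $p$ to $p'$.

For the second, apply Lemma 3.1 to $u(p),u(p'),w(p),w(p')$ and integrate. By the triangle inequality again, the right side is at most $2r^2L_{\bar k_z}(w)$. The map $v\mapsto-\phi_rv$ preserves the measure and exchanges $p$ with $p'$. So the left side equals
$$2\int\big(\operatorname{dist}^2(u(p'),w(p))-\operatorname{dist}^2(u(p),w(p))\big).$$

Since $u$ is harmonic, $\Delta\operatorname{dist}^2(u,Q)\ge2|du|^2$ for every $Q\in\mathcal P$. The mean of a function over a circle of radius $r$, minus its central value, is the integral of its Laplacian against a nonnegative symmetric kernel of mass $2\log\cosh(r/2)$. The mean of $|du|^2$ over $C$ is $2\|k_z\|^2$. Hence the left side is at least $16\log\cosh(r/2)\,\|k_z\|^2$, which is $2r^2(1+O(r^2))\|k_z\|^2$. ∎

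Averaging a quadrilateral inequality in this way is a familiar device in the theory of harmonic maps to spaces of nonpositive curvature. The vector-valued form lets us recover the whole spectrum.

**3.3 Proposition.** *Let $y_j,y_j'\to y$ and $t_j\to\infty$. Let $z_j,z_j'$ be points of the character variety of $C$ with*
$$t_j^{-1}\cdot h_{y_j}(z_j)\to s,\qquad t_j^{-1}\cdot h_{y'_j}(z'_j)\to s'.$$
*Suppose that $\log^+|g(z_j)|-\log^+|g(z_j')|=o(t_j)$ for every regular function $g$ defined over $\mathbb Q$. Then $s=s'$.*

*Proof.* By (1), $k_{z_j}/t_j\to k_s$ and $k_{z'_j}/t_j\to k_{s'}$ in $L^2$, and the harmonic maps are $O(t_j)$-Lipschitz.

Triangulate $C$ with mesh $\delta\ll r$, and consider equivariant maps $w$ which are constant on each open triangle. Let $e$ run over the finite set of $\pi_1(C)$-orbits of ordered pairs of triangles at distance less than $2r$. Let $\mathbf d_e(w)$ be the vector distance between the two corresponding values of $w$. Then
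$$L_\mu(w)=\sum_e\langle\mu_e,\mathbf d_e(w)\rangle,\qquad\mu_e\in\mathfrak a_+ .$$
Let $\mu_e$ denote these coefficients for $\mu=\bar k_s$ and the metric of $C_y$. The coefficients for $\mu=\bar k_{z_j}/t_j$ and the metric of $C_{y_j}$ converge to them.

Choose a rational $\varepsilon>0$, and rational $\mu'_e\in\mathfrak a_+$ with $|\mu_e'-\mu_e|_1<\varepsilon/2$. Put
$$\Phi(w)=\sum_e\big(\langle\mu'_e,\mathbf d_e(w)\rangle+\varepsilon|\mathbf d_e(w)|_\infty\big),\qquad\Phi(z)=\inf_w\Phi(w),$$
where the infimum is over maps equivariant for $z$. For large $j$, the term in $\varepsilon$ absorbs the change of coefficients. The second inequality of 3.2 then gives
$$\liminf\Phi(z_j)/t_j\ge(1-cr^2)\|k_s\|^2.\tag2$$
For $z'_j$, take $w$ equal on each triangle to the value of the harmonic map at its barycentre. The Lipschitz bound and the first inequality of 3.2 give
$$\limsup\Phi(z'_j)/t_j\le\langle\bar k_s,\bar k_{s'}\rangle+c\delta/r+c\varepsilon\,\#\{e\}.\tag3$$

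Next we express $\Phi(z)$ by regular functions. Let $\mathcal R$ be the affine variety of local systems on $C$ with a basis over each triangle. A product $G$ of general linear groups acts on it, and the quotient is the character variety. Declaring the bases orthonormal defines $w$. With a suitable convention for the transport matrix $T_e$, the vector $\mathbf d_e(w)$ is twice the list of its logarithmic singular values.

For an integral $\mu\in\mathfrak a_+$, the number $\frac12\langle\mu,\mathbf d_e\rangle$ is the logarithm of the norm of $T_e$ in the representation of highest weight $\mu$. Likewise $\frac12|\mathbf d_e|_\infty$ is the logarithm of the norm of $T_e\oplus T_e^{-1}$. Taking tensor products, we find an integer $q>0$ and an equivariant morphism $\Psi$ over $\mathbb Q$, from $\mathcal R$ to a representation of $G$, such that
$$q\,\Phi(w)=2\log\|\Psi\|+O(1).$$

Let $I_l$ be homogeneous generators, over $\mathbb Q$, of the invariants of that representation. By Kempf–Ness [20], the infimum of the norm on an orbit is comparable to $\max_l|I_l|^{1/\deg I_l}$. The functions $g_l=I_l\circ\Psi$ are regular on the character variety, and
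$$q\,\Phi(z)=2\max_l\frac{\log|g_l(z)|}{\deg I_l}+O(1).$$
By hypothesis, the positive parts of $\Phi(z_j)$ and $\Phi(z_j')$ therefore differ by $o(t_j)$.

Combine (2) and (3), and let $\varepsilon$, then $\delta$, then $r$ tend to zero. We get $\|k_s\|^2\le\max(0,\langle k_s,k_{s'}\rangle)$, and hence $\|k_s\|^2\le\langle k_s,k_{s'}\rangle$. The same holds with $s$ and $s'$ exchanged. Adding, $\|k_s-k_{s'}\|^2\le0$. ∎

**3.4** Let $\hat N_y$ be the inverse limit of the spaces $\bar N(\mathbb C)$, over all projective compactifications $\bar N$ of $N_y$ defined over $\overline{\mathbb Q}$. It is compact. Put $\partial=\hat N_y\setminus N_y$. Call a subset of $\partial$ *algebraic* if it is the preimage of a closed $\overline{\mathbb Q}$-subvariety of some $\bar N\setminus N_y$.

Choose trace functions $f_l$ which embed $N_y$ in affine space, and put $\tau=1+\log(1+\sum|f_l|^2)$. Let $g$ be a regular function over $\overline{\mathbb Q}$, and let $p,q$ be positive integers. On a suitable $\bar N$ the function
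$$(1+|g|^2)^q\Big(1+\sum|f_l|^2\Big)^{-p}$$
extends continuously to $[0,\infty]$, with algebraic sets of zeros and poles. It follows that $\log(1+|g|^2)/\tau$ extends continuously to $\hat N_y$. Call its boundary value $v(g)$. The set of zeros lies between $\{v(g)<p/q\}$ and $\{v(g)\le p/q\}$, and similarly for the poles.

The map $v=(v(g))_g$ is the boundary map of the Morgan–Shalen compactification. By compactness, the preceding description gives:

(∗) *A compact union of fibres of $v$ is the intersection of the algebraic sets containing it.*

Let $\mathbb S_y=(\mathbb A_y\setminus0)/\mathbb R_+$ be the sphere at infinity of $\mathbb A_y$.

**Corollary.** *The Hitchin map extends continuously to $\pi_y:\partial\to\mathbb S_y$. The extension is jointly continuous in $y$ and the point of $\hat N_y$, and $\pi_y$ factors through $v$.*

*Proof.* The Lipschitz bound gives $\tau\le c(1+\|k_z\|)$. Conversely $\|k_z\|\le c\tau$. Otherwise we could apply 3.3 with $t_j=\|k_{z_j}\|$ and a constant sequence $z_j'$, and get $s=0$ although $\|k_s\|=1$.

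So along a sequence tending to a point of $\partial$, the points $\tau^{-1}\cdot h_y(z)$ stay in a compact set not containing $0$. By 3.3 all their limit points coincide, and depend only on the limits of $y$ and $v$. ∎

**3.5** We can now describe the Hitchin fibres. The manifold $N_y^\circ$ is a submanifold of Hitchin's hyperkähler manifold for $C_y$ [16], and is complex for both the Betti and the Dolbeault structure. It is therefore hyperkähler, of complex dimension $2m$ say. Its Dolbeault symplectic form $\Omega$ has weight one for $\mathbb C^*$.

**Proposition.** *Let $m>0$. Then $A$ is Zariski open and dense in $N_{Dol}$, and the fibres of $A\to B$ are disjoint unions of Lagrangian abelian varieties.*

*Proof.* Let $Y$ be $N_y$ or $N_y\setminus N_y^\circ$. It is algebraic in both structures and stable under $\mathbb C^*$. We claim that $e=\dim h(Y)$ satisfies $2e\le\dim Y$.

Assume $e>0$, and let $\gamma\in H_c^{2e}(h(Y))$ be the class of a general point of a component of dimension $e$. Then $h^*\gamma\neq0$, because the fibre has positive degree for an ample class. As $h(Y)$ is a cone, $\gamma$ is the coboundary of a class $\gamma'$ of degree $2e-1$ on its boundary at infinity. So $h^*\gamma$ is the coboundary of $\pi_y^*\gamma'$.

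The map $\pi_y$ on the boundary of $Y$ factors through the image of that boundary under $v$. By the Bieri–Groves theorem [5], this image is an inverse limit of compact sets of dimension $\le\dim Y-1$. Its Čech cohomology vanishes in higher degrees, so $2e-1\le\dim Y-1$.

Thus $\dim h(N_y)\le m$ and $\dim h(N_y\setminus N^\circ_y)<m$. On the other hand, a fibre of $h$ is projective, so it gives a nonzero homology class in $N_y$. Since $N_y$ is affine of dimension $2m$ in the Betti structure, the fibre has dimension $\le m$. Hence $\dim h(N_y)=m$ and the general fibre lies in $N_y^\circ$. Generic smoothness gives the first assertion.

We have $\Omega=d\iota_\xi\Omega$, where $\xi$ generates the $\mathbb C^*$-action. Holomorphic 1-forms on a smooth projective variety are closed, so the regular fibres are Lagrangian. Their tangent bundles are then dual to their normal bundles, which are trivial. So their components are abelian varieties. ∎

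## 4. Tubes, Tate Motives and Borel's Theorem

It remains to prove that $\kappa$ vanishes on $A$.

**4.1** Let $DM$ be the stable $\infty$-category of motives over $\overline{\mathbb Q}$ with rational coefficients. We use the six operations [11], and write $\mathsf m(Y)$ for the cohomological motive of $Y$.

Each embedding $\overline{\mathbb Q}\to\mathbb C$ gives a Hodge realization, with values in complexes of ind-objects of graded-polarizable mixed Hodge structures [3]. It is monoidal, preserves colimits, and is compatible with the six operations ([1], [29]). Until 4.6 we use only the given embedding.

Let $\mathcal D\subset DM$ be the stable subcategory generated under colimits by the $\mathsf m(Y)$ with $Y$ smooth projective of dimension $\le2m$.

**Lemma.** *Let $G\in\mathcal D$.*

(i) *Every rational class of type $(1,1)$ in $H^j(G)$ comes from a morphism $\mathbb Q(-1)\to G[j]$.*

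(ii) *Realization identifies the complex of maps $G\to\mathbb Q(-2m)$ with the dual of $\operatorname{Gr}^W_{4m}G$.*

*Proof.* (i) We may assume that $G$ is compact. Over $\mathbb C$, realization is bijective on $\operatorname{Hom}(\mathbb Q(-1),G[j])$ for all $j$. It suffices to check this for $G=\mathsf m(Y)$ with $Y$ connected. Both sides are then $\mathbb C^*\otimes\mathbb Q$ for $j=1$. They are $\operatorname{Pic}(Y_{\mathbb C})\otimes\mathbb Q$ for $j=2$, by the Lefschetz theorem on $(1,1)$-classes. They vanish otherwise, by weights and polarizability.

The Hodge side surjects onto the classes of type $(1,1)$, so we get a morphism over $\mathbb C$. Spread it out over a smooth connected $\overline{\mathbb Q}$-variety and specialize at a closed point. This does not change its Betti class.

(ii) Both sides turn colimits into limits, so take $G=\mathsf m(Y)$ with $Y$ connected of dimension $e$. By duality the maps are computed by the motivic cohomology of $Y$ in weight $e-2m$. This is zero for $e<2m$, and for $e=2m$ it is spanned by the trace. ∎

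**4.2** Assume $m>0$ until 4.6. For a closed subvariety $Z\subset\bar N\setminus N_y$, with inclusions $\iota:Z\to\bar N$ and $j:N_y^\circ\to\bar N$, put
$$\operatorname{Tub}(Z)=R\Gamma(Z,\iota^*j_*\mathbb Q)\in DM .$$
This is the motive of the punctured tubular neighbourhood of $Z$ (cf. [23]). It is a commutative algebra under $\mathsf m(N_y^\circ)$, contravariant in the pair $(\bar N,Z)$. By proper base change it depends only on the algebraic subset of $\partial$ defined by $Z$.

Resolve singularities so that $\bar N\setminus N^\circ_y$ and the preimage of $Z$ are simple normal crossings divisors. Purity shows that $\operatorname{Tub}(Z)$ is a successive extension of motives $\mathsf m(Y)(-p)[-p-q]$. Here $p,q\ge0$, and $Y$ is smooth projective with $\dim Y+p\le2m$. Hence $\operatorname{Tub}(Z)\in\mathcal D$, and its $H^1$ has Hodge types in $\{0,1\}^2$.

For a compact union $\mathcal K$ of fibres of $v$, define $\operatorname{Tub}(\mathcal K)$ as the colimit over the algebraic sets containing $\mathcal K$. It has the same two properties. By (∗), its Betti realization is the direct limit of the cohomology of $O\cap N_y^\circ$, as $O$ runs over the neighbourhoods of $\mathcal K$ in $\hat N_y$.

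**4.3** Choose a compact polyhedron $\Sigma$ which is a deformation retract of $B/\mathbb R_+$, and lift it to $B$. It suffices to prove that $\kappa$ vanishes on $A_\Sigma=h^{-1}(\Sigma)$.

Fix a Riemannian metric on $B/\mathbb R_+$. For $\sigma=(y,s)\in\Sigma$ and small $r$, let $\mathcal K(\sigma,r)$ be the preimage under $\pi_y$ of the closed ball of radius $r$ about $s$ in $B_y/\mathbb R_+$. Its neighbourhoods in $\hat N_y$ have a cofinal system consisting of preimages of truncated cones over slightly larger balls. So $\operatorname{Tub}(\mathcal K(\sigma,r))$ has the cohomology of the Hitchin fibre $A_\sigma$.

We identify the varieties $N_y$ for nearby $y$ by the flat structure. By the joint continuity in 3.4, we can choose small radii $r_0\ll r_1\ll\dots\ll r_{\dim\Sigma+1}$ such that
$$\mathcal K(\sigma',r_l)\subset\mathcal K(\sigma,r_{l+1})\quad\text{whenever }\operatorname{dist}(\sigma,\sigma')\le r_0 .$$
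Triangulate $\Sigma$ with mesh less than $r_0$. For a simplex $\alpha$ with barycentre $\sigma_\alpha$, put
$$F_\alpha=\operatorname{Tub}\big(\mathcal K(\sigma_\alpha,r_{1+\dim\alpha})\big).$$
These form a diagram $F$ of commutative algebras in $DM$, contravariant on the poset of simplices. It receives a map from the locally constant diagram $\mathsf m(N^\circ)$. We write $R\Gamma(\Sigma,-)$ for the limit of a diagram over this finite poset.

For large $t$, scaling the Higgs field by $t$ carries $A_\alpha=h^{-1}(\alpha)$ into any given neighbourhood of the compact set defining $F_\alpha$. This gives a map of diagrams from the Betti realization of $F$ to $R\Gamma(A_\alpha,\mathbb Q)$. It is an isomorphism, as one sees on the fibre over $\sigma_\alpha$.

Thus the Betti realization of $\mathsf m(N^\circ)\to F$ is restriction to $A_\Sigma$. The cohomology objects of $F$ are the local systems $\mathbb H^k$ with stalks $H^k(A_\sigma,\mathbb Q)$.

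**4.4** The space $X\times_SN^\circ$ is locally the product of an open set of $X$ with $N_y^\circ$. On it, $\mathcal U$ is locally pulled back from an algebraic bundle on $N_y^\circ$ defined over $\overline{\mathbb Q}$. A good covering of $X$ therefore presents $\mathcal U$ as a vector bundle on a simplicial smooth variety, and this bundle has a motivic Chern character. In this construction $X$, $S$ and $R^b$ are purely topological and carry weight zero.

The component of $ch_i$ along $R^b$ is a class
$$\chi\in H^{a+1}\big(S,\ \mathsf m(N^\circ)\otimes R^b(i)\big).$$
The Hodge structure $H^j(N^\circ,R^b)$ arising here has types $(p,q)$ with $p,q\le j$. Since $a+1<i$, the absolute Hodge cohomology group which receives $\chi$ is
$$H^a(N^\circ,R^b)\otimes\mathbb C/\mathbb Q(i).$$

*The realization of $\chi$ in this group is $\pm(2\pi\sqrt{-1})^i\kappa$.*

To see this, let $\mathrm{Fil}^i$ consist of the forms with at least $i$ holomorphic differentials along $N_y^\circ$. Form Deligne cohomology with this filtration. In it, $ch_i$ is represented by the differential character of any connection which is flat along $X$ and of type $(1,0)$ along $N_y^\circ$. Indeed, the class of that character is independent of the connection, natural and additive. So the splitting principle reduces the assertion to line bundles, as in [9], [14].

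Forms in $\mathrm{Fil}^i$ vanish over the $(i-1)$-skeleton of $N^\circ$. Restricting there gives the definition of $\kappa$ in 2.1.

We also need the class $\ell\in H^2(S,\mathsf m(N^\circ)(2))$ obtained by integrating $ch_2(\mathcal U)$ along $C$. By Chern–Weil theory, on $N_y^\circ$ it is a nonzero multiple of the class of Goldman's symplectic form. That form is a combination of the Dolbeault Kähler form and a real component of $\Omega$, and $\Omega$ vanishes on $A_\sigma$. So $\ell|_{A_\sigma}$ is a nonzero multiple of a Kähler class.

**4.5 Proposition.** *There is a morphism of diagrams in $DM$*
$$\varphi:F\longrightarrow\bigoplus_{k=0}^{2m}\mathbb H^k(-k)[-k]$$
*whose Betti realization is an isomorphism.*

*Proof.* On each component of $A_\sigma$ the top cohomology is spanned by $\ell^m$, so it has type $(2m,2m)$. It is also $\Lambda^{2m}H^1$, where $H^1$ has dimension $2m$ and types in $\{0,1\}^2$. Hence $\mathbb H^1$ has type $(1,1)$, and $\mathbb H^k$ has type $(k,k)$.

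In particular $\operatorname{Gr}^W_{4m}F=\mathbb H^{2m}[-2m]$. Maps of diagrams are finite limits of the mapping complexes of their terms. So Lemma 4.1(ii) gives a morphism
$$\varphi_{2m}:F\to\mathbb H^{2m}(-2m)[-2m]$$
inducing the identity on top cohomology.

Next let $\mathbb L$ be the dual of the local system $\mathbb H^1$, placed in weight zero, and put $G=R\Gamma(\Sigma,F\otimes\mathbb L)\in\mathcal D$. The Leray spectral sequence of $G$ degenerates for reasons of weight. It gives an exact sequence of mixed Hodge structures
$$0\to H^1(\Sigma,\mathbb H^0\otimes\mathbb L)\to H^1(G)\to H^0(\Sigma,\mathbb H^1\otimes\mathbb L)\to0 .$$
Multiply by $\ell^m$, and apply the edge map $H^{2m+1}(G)\to H^1(\Sigma,\mathbb H^{2m}\otimes\mathbb L)$. Up to a Tate twist, the composite is a morphism of Hodge structures which is bijective on the left-hand term. Its kernel splits the sequence.

So the identity of $\mathbb H^1$ lifts to a class of type $(1,1)$ in $H^1(G)$. By Lemma 4.1(i) it comes from a morphism of diagrams
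$$\psi:\mathbb H^1(-1)[-1]\to F$$
inducing the identity on $H^1$.

For $k<2m$, multiply $F$ by $2m-k$ copies of $\psi$, apply $\varphi_{2m}$, and sum over the components of the fibre. By adjunction this gives
$$F\to\mathbb L^{\otimes(2m-k)}(-k)[-k].$$
By Poincaré duality on tori, this map identifies $\mathbb H^k$ with the alternating tensors on the separate components. These form a direct summand of the local system $\mathbb L^{\otimes(2m-k)}$. Projecting onto it defines $\varphi_k$. Take $\varphi=\bigoplus\varphi_k$. ∎

**4.6** *End of the proof of Theorem 1.4.* If $m=0$, take for $\Sigma$ a finite model of $S$, put $F=\mathsf m(N^\circ)=\mathbb Q$, and let $\varphi$ be the identity. In every case let $\chi_k$ be the image of $\chi$ in the $k$-th summand of the target of $\varphi$. Only the indices $k\le a$ contribute to $\kappa|_{A_\Sigma}$.

For these, $w=i-k\ge2$. By Borel's theorem [8], the motivic cohomology of $\overline{\mathbb Q}$ in weight $w$ is $K_{2w-1}(\overline{\mathbb Q})_{\mathbb Q}$, concentrated in degree one. Moreover an element is zero if its regulators in $\mathbb C/\mathbb R(w)$ vanish for all embeddings of $\overline{\mathbb Q}$. (For the agreement of the two regulators up to a nonzero factor, see [2].) Thus
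$$\chi_k\in H^{a-k}(\Sigma,\mathbb H^k\otimes R^b)\otimes K_{2w-1}(\overline{\mathbb Q}).$$

Now take any embedding $\overline{\mathbb Q}\to\mathbb C$. It realizes $N^\circ$ as the corresponding part of a Galois conjugate component of the character varieties. The family $X\to S$ is unchanged. Since $\mathcal U$ is defined over $\mathbb Q$, 4.4 shows that $\chi$ is realized by the class $\kappa$ of that conjugate component. By Lemma 2.2, this realization has coefficients in $\mathbb R(i)/\mathbb Q(i)$.

The Betti realization of $\mathsf m(N^\circ)\to\mathbb H^k(-k)[-k]$ is $\mathbb Q$-linear. So the regulator of $\chi_k$ has coefficients in $\mathbb R(w)/\mathbb Q(w)$, and it vanishes in $\mathbb C/\mathbb R(w)$. This holds for every embedding, so $\chi_k=0$.

Return to the given embedding. There $\varphi$ is an isomorphism on Betti cohomology, and it carries $\kappa|_{A_\Sigma}$ to the regulators of the $\chi_k$. Hence $\kappa|_A=0$. Together with 3.5 this proves Theorem 1.4, and with it the Main Theorem and Theorem 1.1. ∎

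## 5. The Range of the Theorem

**5.1 Example.** The bound $i\ge\dim S+2$ cannot be lowered. Let $E_1,\dots,E_i$ be elliptic curves, and let $S$ be an affine open subset of $\prod_{j<i}\operatorname{Pic}^0(E_j)$. On $X=S\times\prod_{j\le i}E_j$, the product $L'$ of the Poincaré bundles of the first $i-1$ curves has a relative flat connection. Let $L''$ be a flat line bundle on $E_i$ with monodromy of infinite order. Put $E=(L'\otimes L'')^{\oplus i}$.

The component of $\hat c_i(E)$ involving $H^1(E_i)$ is
$$i\,c_1(L')^{i-1}\cup\hat c_1(L'').$$
The class $c_1(L')^{i-1}$ has a nonzero component given by the holomorphic volume form of $\prod_{j<i}\operatorname{Pic}^0(E_j)$. It therefore survives on every dense Zariski open subset of $S$. So $\hat c_i(E)$ is not generically torsion, although $i=\dim S+1$.

**5.2** The statement about secondary classes in 1.1 carries no hypothesis at infinity. The statement about Deligne–Beilinson cohomology does. The connection obtained by spreading out a flat bundle usually has poles of higher order along the boundary of $S$, and for such connections I have not proved that $\hat c_i$ lifts the Deligne–Beilinson class.

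**Question.** Let $E$ be an arbitrary relative flat bundle and $i\ge\dim S+2$. Does $\hat c_i(E)$ map to the Deligne–Beilinson class of $E$, rationally and over a dense open subset of $S$?

A positive answer would remove the logarithmic hypothesis from Theorem 1.1.
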